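\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Innb}{\overline{\operatorname{Inn}}}
\newcommand{\Outb}{\overline{\operatorname{Out}}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\rL}{\operatorname{L}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\vphi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Nb}{\overline{N}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}

\begin{document}

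\begin{center}
{\LARGE\bf Every Polish group is the automorphism group of a II$_\mathbf{1}$ factor modulo approximately inner automorphisms}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We prove that for every Polish group $G$ there is a II$_1$ factor $M$ with separable predual such that $\Aut(M)/\Innb(M)$ is isomorphic with $G$ as a topological group. In other words, every Polish group occurs as the largest Hausdorff quotient of an outer automorphism group $\Out(M)$.
\end{abstract}

\section{Introduction and statements of main results}

The most basic bimodules over a II$_1$ factor $M$ are those of left and right dimension one. Up to isomorphism, they form the group $\Out(M)=\Aut(M)/\Inn(M)$. When $M$ has separable predual, $\Aut(M)$ is a Polish group, but $\Out(M)$ is Hausdorff only if $M$ is full. The invariant that is a Polish group for every such $M$ is
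$$\Outb(M):=\Aut(M)/\Innb(M)\;,$$
where $\Innb(M)$ is the group of approximately inner automorphisms. It equals $\Out(M)$ when $M$ is full. By a theorem of Connes \cite{C}, it is also the group of dimension one bimodules up to weak equivalence.

Popa's deformation/rigidity theory made it possible to prescribe such invariants. Ioana, Peterson and Popa \cite{IPP} realized every second countable compact abelian group as $\Out(M)$. Finitely presented groups, and then all countable groups, were obtained in \cite{PV1,V1}. Falgui\`eres and Vaes realized all second countable compact groups in \cite{FV1}, and in \cite{FV2} they realized the representation category of such a group as the category of all finite index bimodules. Deprez \cite{De} and Popa and Vaes \cite{PV2} treated further classes of Polish groups, including centralizers of measure preserving actions. Vaes recently showed that every second countable locally compact group is such a centralizer. We refer to the introduction of \cite{NV} for this result and for the general question of which Polish groups arise from full factors.

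All groups in this list are closed subgroups of the unitary group of a Hilbert space. Many Polish groups are not. For instance, the group of increasing homeomorphisms of $[0,1]$ has no non-trivial continuous unitary representation \cite{Me}. Our main theorem says that for $\Outb(M)$ there is no restriction at all.

\begin{theo}\label{thm.main}
Let $G$ be a Polish group. There exists a II$_1$ factor $M$ with separable predual such that $\Outb(M)\cong G$ as topological groups. One can take $M$ to be McDuff and to contain any given II$_1$ factor with separable predual.
\end{theo}

So the homeomorphism group of the Hilbert cube, the isometry group of the Urysohn space and the additive group of any separable Banach space all occur. Our factors are not full, and Theorem \ref{thm.main} does not decide which Polish groups are $\Out(M)$ for a full factor $M$.

As in \cite{IPP,FV1,FV2}, we use an amalgamated free product to force every automorphism to fix a property (T) subfactor. As in \cite{De,PV2}, the remaining symmetries come from the centralizer of a group action. We then take a crossed product by a countable group $N$ that is not discrete in this centralizer, so that its whole closure becomes approximately inner. Factors of this kind can have non-conjugate Cartan subalgebras \cite{CJ1}, and we do not try to locate a Cartan subalgebra. Instead we attach to each automorphism a projection valued measure on the centralizer, and read off its class in $\Outb(M)$ from the support of that measure. The groups we need are supplied by the following result.

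\begin{theo}\label{thm.groups}
Let $G$ be a Polish group. There are commuting countable groups $\Sigma$ and $N$ of measure preserving transformations of a standard probability space with the following properties. The normalizer $K$ of $N$ inside the centralizer of $\Sigma$ is closed, $K/\Nb\cong G$, and the assumptions at the beginning of Section \ref{sec.main} hold.
\end{theo}

In particular, $G$ is a quotient of a closed subgroup of the unitary group. For abelian $G$ this was shown in \cite{GP}. What matters here is the more precise form: $K$ is an entire normalizer, and the kernel is the closure of a countable normal subgroup. We build $K$ from a group acting on a graph with weighted walls. The passage from walls to measure preserving actions is in the spirit of \cite{RS}.

\section{Preliminaries}

All II$_1$ factors have separable predual. We write $M^n=\operatorname{M}_n(\C)\ot M$, and $M^t$ for amplifications. A transformation $\vphi\in\Aut(X,\mu)$ is identified with the automorphism $a\mapsto a\circ\vphi^{-1}$ of $\rL^\infty(X)$.

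\subsection{Polish groups and approximately inner automorphisms}

We use three standard facts on Polish groups. A continuous surjective homomorphism is open. A closed subgroup of countable index is open. A continuous homomorphism from a dense subgroup to a Polish group extends continuously.

\begin{theo}[Theorem 3.1 in \cite{C}]\label{thm.connes}
An automorphism $\theta$ of a II$_1$ factor $M$ is approximately inner if and only if for all $x_1,\ldots,x_r\in M$ and $\eps>0$, there is a unit vector $\xi\in\rL^2(M)$ with $\|\theta(x_i)\xi-\xi x_i\|_2<\eps$ for all $i$.
\end{theo}

\subsection{Intertwining by bimodules and amalgamated free products}

Let $P$ and $B$ be von Neumann subalgebras of a tracial von Neumann algebra $M$. Following Popa \cite{P1}, we write $P\prec_M B$ if there are a normal, possibly non-unital, $*$-homomorphism $\psi:P\to B^n$ and a non-zero partial isometry $v\in(\C^n)^*\ot M$ with $xv=v\psi(x)$ for all $x\in P$. Equivalently, $\rL^2(M)\ot_B\rL^2(M)$ has a non-zero $P$-central vector. The same notation is used for subalgebras of matrix algebras over $M$.

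\begin{theo}[Theorems 1.1 and 5.1 in \cite{IPP}, as stated in Section 2 of \cite{FV2}]\label{thm.IPP}
Let $M=P*_C B$ be a tracial amalgamated free product, where $P$ is a factor.
\begin{enumerate}
\item Let $Q\subset P$ with $Q\not\prec_P C$. Every $Q$-$P$-subbimodule of $\rL^2(M)$ of finite right dimension lies in $\rL^2(P)$. In particular, $Q'\cap M\subset P$.
\item Let $Q\subset M$ be a II$_1$ subfactor with property (T) and $Q\not\prec_M B$. Then $Q$ is unitarily conjugate to a subalgebra of $P$.
\end{enumerate}
\end{theo}

We also use \cite[Proposition 12]{OP}. If $P=Q\ovt D$ is a tensor product of II$_1$ factors and $D_1\subset P$ is a subfactor with factorial relative commutant and $D_1\prec_P D$, then $D_1$ is unitarily conjugate to a subalgebra of $D^t$ in the decomposition $P=Q^{1/t}\ovt D^t$, for some $t>0$.

\subsection{A rigid factor}

\begin{lemm}\label{lem.Q}
Let $B$ and $Q_0$ be II$_1$ factors. There is a property (T) II$_1$ factor $Q\supset Q_0$ with trivial outer automorphism group and trivial fundamental group, such that no non-zero corner of $Q$ embeds into any $B^n$. Moreover, $Q$ has a hyperfinite subfactor $R$ such that $\rL^2(Q)\ominus\rL^2(R)$ is a multiple of the coarse $R$-$R$-bimodule.
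\end{lemm}

\begin{proof}
Let $R$ be the hyperfinite II$_1$ factor. No II$_1$ factor contains all others \cite{Oz}, so there is a II$_1$ factor $Q_1$ that does not embed into $B\ovt R$. By \cite{CDI}, every II$_1$ factor, and in particular $Q_0\ovt Q_1$, embeds into a property (T) factor $Q$ with trivial outer automorphism group and trivial fundamental group. If a corner of $Q$ embedded into $B^n$, then $Q$ would embed into some $B^t\subset(B\ovt R)^t\cong B\ovt R$, which is impossible. The last statement holds for every II$_1$ factor by \cite{P2}.
\end{proof}

If $Q\subset M$ is a property (T) subfactor and $(w_k)$ is a bounded sequence in $M$ that asymptotically commutes with $Q$, then $\|w_k-E_{Q'\cap M}(w_k)\|_2\to0$, see \cite{CJ2}.

\subsection{Median graphs}\label{sec.median}

A connected graph is \emph{median} if for any three vertices there is a unique vertex, their median, that lies on a geodesic between any two of them. These are the $1$-skeleta of CAT(0) cube complexes. A \emph{wall} is a class of edges for the equivalence relation generated by being opposite in a square. We use the following standard facts, see \cite{Mu,Ch}.

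\begin{itemize}
\item[(M1)] Each wall cuts the graph into two \emph{half-spaces}. A geodesic crosses each wall separating its endpoints once, and no other wall. The median of three vertices lies on the majority side of each wall.
\item[(M2)] A convex subgraph is closed under medians. Its walls are the traces of the walls that meet it, and the nearest point projection onto it preserves the sides of those walls.
\item[(M3)] A connected induced subgraph is convex if it contains the fourth vertex of every square of which it contains three vertices.
\item[(M4)] Arrange median graphs along a tree, and join adjacent ones by a product $Y\times\{\text{edge}\}$ whose two ends are glued to convex subgraphs. The result is median, the original graphs are convex in it, and a geodesic crosses each such product at most once. An increasing union of median graphs, each convex in the next, is median.
\end{itemize}

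\section{Proof of Theorem \ref{thm.main}}\label{sec.main}

Fix a standard probability space $(X,\mu)$ and put $A=\rL^\infty(X)$. Fix commuting countable infinite ICC subgroups $\Sigma$ and $N$ of $\Aut(X,\mu)$. Denote by $Z$ the centralizer of $\Sigma$ and by $\Nb\subset Z$ the closure of $N$. Put
$$K=\{\vphi\in Z\mid\vphi N\vphi^{-1}\subset\Nb\}\;.$$
Call a subgroup $\Sigma_0<\Sigma$ \emph{large} if every non-trivial element of $\Sigma$ has infinitely many $\Sigma_0$-conjugates.

\subsubsection*{Assumptions}
\begin{enumerate}
\item\label{A1} The group $\Sigma$ is amenable and ergodic. The fixed point algebras $A^{\Sigma_0}$ of its large subgroups generate $A$.
\item\label{A2} The group $N$ is perfect, is not ergodic and is not discrete.
\item\label{A3} Every $\vphi\in K$ satisfies $\vphi N\vphi^{-1}=N$.
\item\label{A4} For every neighborhood $O$ of $1$ in $K$, there are an open subgroup $U<K$ and a sequence $t_j\in N\cap O$ such that, for each non-trivial $n\in N\cap U$, the sequence $t_jnt_j^{-1}$ eventually leaves every finite set.
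\end{enumerate}

By assumption \ref{A3}, the closed set $K$ is the normalizer of $N$ in $Z$. So $K$ is a Polish group with closed normal subgroup $\Nb$. The centralizer in $K$ of any $n\in N$ is closed and of countable index, hence open.

Put $R=\rL(\Sigma)$, $D=\rL(N)$ and $B=A\rtimes(\Sigma\times N)$. For large $\Sigma_0$, a Fourier expansion gives $\rL(\Sigma_0)'\cap(A\rtimes\Sigma)=A^{\Sigma_0}$. Taking $\Sigma_0=\Sigma$ shows that $R'\cap B=D$, so $B$ is a II$_1$ factor. By \cite{C}, $R$ is hyperfinite. Choose $Q\supset R$ as in Lemma \ref{lem.Q}, for this $B$ and any prescribed $Q_0$. Define
$$M_0=Q*_R(A\rtimes\Sigma)\qquad\text{and}\qquad M=M_0\rtimes N\;,$$
where $N$ acts trivially on $Q$. Then
$$M=P*_CB\qquad\text{with}\qquad P=Q\ovt D\quad\text{and}\quad C=R\ovt D\;.$$
Every $\vphi\in K$ defines $\alpha_\vphi\in\Aut(M)$, which is the identity on $Q$, equals $\vphi$ on $A$, and maps $u_n$ to $u_{\vphi n\vphi^{-1}}$ for $n\in N$. The homomorphism $\alpha:K\to\Aut(M)$ is continuous, and $\alpha_n=\Ad u_n$.

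\begin{theo}\label{thm.general}
Under the above assumptions, $M$ is a McDuff II$_1$ factor and $\alpha$ induces an isomorphism of Polish groups $K/\Nb\to\Outb(M)$.
\end{theo}

The proof takes four lemmas.

\begin{lemm}\label{lem.commutant}
For large $\Sigma_0$ we have $\rL(\Sigma_0)'\cap M=A^{\Sigma_0}\rtimes N$. In particular, $Q'\cap M=D$ and $M$ is a II$_1$ factor.
\end{lemm}

\begin{proof}
The $R$-$R$-bimodule $\rL^2(M_0)\ominus\rL^2(A\rtimes\Sigma)$ is a sum of tensor products over $R$, each involving $\rL^2(Q)\ominus\rL^2(R)$. So it embeds into a multiple of the coarse bimodule and has no non-zero central vector for the diffuse algebra $\rL(\Sigma_0)$. Hence $\rL(\Sigma_0)'\cap M_0=A^{\Sigma_0}$. Since $N$ commutes with $\Sigma$, the first statement follows. Taking $\Sigma_0=\Sigma$ gives $D\subset Q'\cap M\subset R'\cap M=D$, and $D$ is a factor.
\end{proof}

\begin{lemm}\label{lem.fixQ}
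After composing with an inner automorphism, every $\theta\in\Aut(M)$ satisfies
\begin{equation}\label{eq.normalized}
\theta|_Q=\id\;,\qquad\theta(D)=D\;,\qquad\theta(A\rtimes N)=A\rtimes N\;.
\end{equation}
\end{lemm}

\begin{proof}
{\bf Step 1.} We may assume that $\theta(P)=P$.

By the choice of $Q$, no copy of $Q$ intertwines into $B$ or into $C$. By Theorem \ref{thm.IPP}.2, we may assume that $\theta(Q)\subset P$. Theorem \ref{thm.IPP}.1 then gives $\theta(D)\subset P$, so $\theta(P)\subset P$. In the same way, $v^*\theta^{-1}(P)v\subset P$ for some unitary $v$. Since $P\subset\theta^{-1}(P)$, we get $Pv\subset vP$, and Theorem \ref{thm.IPP}.1 gives $v\in P$. So $\theta^{-1}(P)\subset P$.

{\bf Step 2.} We have $\theta(D)\prec_PD$.

Since $N$ is not ergodic, $A$ contains a non-scalar element commuting with $D$. So $D'\cap M\not\subset P$, and therefore $\theta(D)'\cap M\not\subset P$. By Theorem \ref{thm.IPP}.1, $\theta(D)\prec_PC$. Take a unital $\psi:\theta(D)\to pC^np$ and a non-zero partial isometry $v$ over $P$ with $xv=v\psi(x)$. Cutting $\psi$, we may assume that $E_{C^n}(v^*v)$ has support $p$.

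Suppose that $\psi(\theta(D))\prec_CD$, with intertwiner $w=pw$ over $C$. Then $w^*E_{C^n}(v^*v)w\neq0$, so $vw\neq0$. The polar part of $vw$ shows that $\theta(D)\prec_PD$.

Suppose instead that $\psi(\theta(D))\not\prec_CD$. The $C$-$C$-bimodule $\rL^2(P)\ominus\rL^2(C)$ is a multiple of $\rL^2(C)\ot_D\rL^2(C)$. Hence the relative commutant of $\psi(\theta(D))$ in $pP^np$ lies in $C^n$. This relative commutant contains $v^*\theta(Q)v$, and $vv^*\in\theta(D)'\cap P=\theta(Q)$. So a corner of $Q$ embeds into $B^n$, a contradiction.

{\bf End of the proof.} By \cite[Proposition 12]{OP}, we may assume that $\theta(D)\subset D^t$ in $P=Q^{1/t}\ovt D^t$. Taking commutants gives $Q^{1/t}\subset\theta(Q)$. By the splitting theorem of \cite{GK}, $\theta(Q)=Q^{1/t}\ovt L$ for a subfactor $L\subset D^t$. It follows that $Q\cong Q^{1/t^2}\ovt L\ovt L$. If $L$ were infinite dimensional, the flip of $L\ovt L$ would give an outer automorphism of $Q$. So $L\cong\operatorname{M}_k(\C)$, and $k=t$ because $Q$ has trivial fundamental group. All unital copies of $\operatorname{M}_k(\C)$ in $D^k$ are unitarily conjugate, so $\theta(Q)$ is unitarily conjugate to $Q$. Since $\Out(Q)$ is trivial, we may assume that $\theta|_Q=\id$.

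By Lemma \ref{lem.commutant}, $\theta$ now preserves $D$ and each $A^{\Sigma_0}\rtimes N$ with $\Sigma_0$ large. These algebras generate $A\rtimes N$ by assumption \ref{A1}.
\end{proof}

Let $\theta$ satisfy \eqref{eq.normalized}. Identify $\cH=\rL^2(A\rtimes N)$ with $\rL^2(D)\ot\rL^2(A)$ through $\xi\ot a\mapsto\xi a$. For $n\in N$, define $\rho_n$ on $\rL^2(D)$ by $\rho_n\xi=\xi u_n$. The algebra $D$ acts on $\rL^2(D)$ from the left.

\begin{lemm}\label{lem.measure}
There is a unique projection valued measure $\bE$ on $Z$, acting on $\rL^2(D)$, such that left multiplication by $\theta(b)$ on $\cH$ is given by
\begin{equation}\label{eq.E}
\theta(b)=\int_Zd\bE(\vphi)\ot\vphi(b)\qquad\text{for all }b\in A\;.
\end{equation}
For all $n\in N$ and Borel sets $S\subset Z$,
\begin{equation}\label{eq.cov}
\rho_n\bE(S)\rho_n^*=\bE(n^{-1}S)\qquad\text{and}\qquad\theta(u_n)\bE(S)\theta(u_n)^*=\bE(Sn^{-1})\;.
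\end{equation}
Only scalars commute with both $\bE$ and $\rho(N)$. The support of $\bE$ is $\Nb\vphi_0$ for some $\vphi_0\in K$.
\end{lemm}

\begin{proof}
Let $\cZ$ be the abelian von Neumann algebra on $\cH$ generated by the left action of $\theta(A)$ and the right action of $A$. Then $1\ot A\subset\cZ\subset\operatorname{B}(\rL^2(D))\ovt A$. Conjugation by $\Sigma$ acts on $\cH$ through the second tensor factor only. It normalizes $\cZ$, because $\theta$ fixes $R$.

By ergodicity, the weakly closed convex hull of the $\Sigma$-orbit of any $T\in\cZ$ contains $(\id\ot\tau)(T)\ot1$. Applying this to $(1\ot a)T$ with $a\in A$, we see that all slices of $T$ give elements of $\cZ$. Hence $\cZ=\cC\ovt A$, where $\cC\ot1=\cZ^\Sigma$.

We can also identify $\cH$ with $\rL^2(A)\ot\rL^2(D)$ through $b\ot\xi\mapsto\theta(b)\xi$. The same argument shows that $\cZ$ is the tensor product of $\cZ^\Sigma$ and $\theta(A)$. So $T\ot b\mapsto(T\ot1)\theta(b)$ is an automorphism of $\cC\ovt A$. It fixes $\cC$ and commutes with $\Sigma$. It therefore preserves $\id\ot\tau$, the unique normal $\Sigma$-invariant expectation onto $\cC$. Such an automorphism is a measurable field of elements of $Z$ over the spectrum of $\cC$. Pushing forward the spectral measure of $\cC$ gives \eqref{eq.E}. The measure $\bE$ is unique, because the functions $\vphi\mapsto\tau(a\vphi(b))$ generate the Borel structure of $Z$.

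Right multiplication by $u_n$ on $\cH$ equals $\rho_n\ot n^{-1}$ and commutes with $\theta(b)$. Also $\theta(u_n)\theta(b)\theta(u_n)^*=\theta(n(b))$. Uniqueness now gives \eqref{eq.cov}.

An operator commuting with $\rho(N)$ is an element $d\in D$. If it also commutes with $\bE$, then $d$ commutes with $\theta(A)$. So $\theta^{-1}(d)\in A'\cap D$, which is $\C1$ because $N$ acts faithfully on $A$.

By \eqref{eq.cov}, the support $S_0$ of $\bE$ is invariant under left and right translation by $N$. If an open set $O$ meets $S_0$, then $\bE(NO)$ is non-zero and commutes with $\bE$ and $\rho(N)$, so $\bE(NO)=1$. Letting $O$ run through a countable base, we find $\vphi_0\in S_0$ with $S_0=\Nb\vphi_0$. Then $\vphi_0N\subset\Nb\vphi_0$, which means that $\vphi_0\in K$.
\end{proof}

Replacing $\theta$ by $\theta\circ\alpha_{\vphi_0}^{-1}$ preserves \eqref{eq.normalized} and moves the support of $\bE$ to $\Nb$.

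\begin{lemm}\label{lem.approx}
If $\theta$ satisfies \eqref{eq.normalized} and $\bE$ has support $\Nb$, then $\theta$ is approximately inner.
\end{lemm}

\begin{proof}
{\bf Step 1.} If $\xi\in\rL^2(D)$ has its $\bE$-support in the centralizer of $n\in N$, then $\theta(u_n)\xi=\xi u_n$.

The sets $S_{n,m}=\{\vphi\in\Nb\mid\vphi n\vphi^{-1}=m\}$, $m\in N$, partition $\Nb$. For $\vphi\in S_{n,m}$ we have $m^{-1}\vphi=\vphi n^{-1}$, and this element again lies in $S_{n,m}$. So
$$L_n=\sum_{m\in N}\rho_m\,\bE(S_{n,m})$$
is a unitary with $L_n\bE(S)L_n^*=\bE(Sn^{-1})$. It commutes with $\rho(N)$, since $\rho_k\rho_m\rho_k^*=\rho_{k^{-1}mk}$ and $k^{-1}S_{n,m}=S_{n,k^{-1}mk}$. By Lemma \ref{lem.measure}, $\theta(u_n)=\chi(n)L_n$ for a scalar $\chi(n)$.

On the part of the spectrum at $\vphi$, the operator $L_nL_{n'}$ is right multiplication by the group element
$$(\vphi n'\vphi^{-1})\,(\vphi n'^{-1}nn'\vphi^{-1})=\vphi nn'\vphi^{-1}\;.$$
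So $L_nL_{n'}=L_{nn'}$ and $\chi$ is a character. Since $N$ is perfect, $\chi=1$.

{\bf Step 2.} Let $y$ belong to the $*$-algebra generated by $Q$, $A$ and the $u_n$, and let $\eps>0$. There is a neighborhood $O_1$ of $1$ in $K$ such that $\|\theta(y)\xi-\xi y\|_2\leq\eps\|\xi\|_2$ for all $\xi\in\bE(O_1)\rL^2(D)$.

By the Leibniz rule, it suffices to consider generators. For $y\in Q$ the left side is zero. For $y=u_n$ use Step 1 and the fact that the centralizer of $n$ is open. For $y\in A$, formula \eqref{eq.E} gives
$$\|\theta(y)\xi-\xi y\|_2^2=\int\|\vphi(y)-y\|_2^2\;d\langle\xi,\bE(\vphi)\xi\rangle\;.$$

{\bf End of the proof.} Take $x_1,\ldots,x_r\in M$ and $\eps>0$. Choose $y_i$ as in Step 2 with $\|x_i-y_i\|_2<\eps$, and choose $O_1$ that works for all $y_i$. Take a symmetric open neighborhood $O$ with $O^3\subset O_1$, and take $U$ and $(t_j)$ from assumption \ref{A4}. Since $1$ is in the support of $\bE$, there is a unit vector $\xi\in\bE(O\cap U)\rL^2(D)$.

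By \eqref{eq.cov}, both $\xi u_n$ and $\theta(u_n)\xi$ are orthogonal to $\xi$ when $n\notin U$. So $h=\xi^*\xi$ and $h'=\theta^{-1}(\xi\xi^*)$ belong to $\rL^1(\rL(N\cap U))$ and have trace one. Approximate them in $\rL^1$ by finite linear combinations of the $u_n$, $n\in N\cap U$. Assumption \ref{A4} then shows that $u_{t_j}hu_{t_j}^*$ and $u_{t_j}h'u_{t_j}^*$ converge to $1$ weakly in $\rL^1(M)$. Therefore the unit vectors $\xi_j=\theta(u_{t_j})\xi u_{t_j}^*$ satisfy
$$\|\xi_jx\|_2\to\|x\|_2\qquad\text{and}\qquad\|\theta(x)\xi_j\|_2\to\|x\|_2\qquad\text{for all }x\in M\;.$$
Their $\bE$-support lies in $t_jOt_j^{-1}\subset O_1$. So $\limsup_j\|\theta(x_i)\xi_j-\xi_jx_i\|_2\leq3\eps$ for every $i$, and Theorem \ref{thm.connes} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.general}]
By Lemmas \ref{lem.fixQ}, \ref{lem.measure} and \ref{lem.approx}, the continuous homomorphism $K\to\Outb(M)$ is surjective. Its kernel contains $N$, and hence $\Nb$.

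Conversely, let $\alpha_\vphi=\lim_k\Ad w_k$. The unitaries $w_k$ asymptotically commute with $Q$. So $d_k=E_D(w_k)$ satisfies $\|w_k-d_k\|_2\to0$. Write $d_k=\sum_nd_k(n)u_n$. For $b\in A$,
$$\sum_{n\in N}|d_k(n)|^2\,\|\vphi(b)-n(b)\|_2^2=\|\vphi(b)d_k-d_kb\|_2^2\to0\;,$$
while $\sum_n|d_k(n)|^2\to1$. Summing over a finite set of elements $b$, we find that $\vphi\in\Nb$. The induced continuous bijection $K/\Nb\to\Outb(M)$ is an isomorphism of Polish groups.

Finally, $N$ is not discrete. So for $O$ and $U$ as in assumption \ref{A4} there is a non-trivial $n\in N\cap U\cap O$, and some $t_j$ does not commute with it. Letting $O$ shrink gives two central sequences of group unitaries that do not asymptotically commute. So $M$ is McDuff.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Apply Theorem \ref{thm.general} to the groups given by Theorem \ref{thm.groups}. The factor $M$ contains $Q$, and hence the prescribed factor $Q_0$.
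\end{proof}

\section{Proof of Theorem \ref{thm.groups}}

Fix a Polish group $G$ with identity $e$, a compatible left invariant metric $d\leq1/4$, and a countable dense subgroup $G_0$. We first construct a countable group $\Gamma$ with a surjection onto $G_0$, acting on a graph. Small elements of $G_0$ will have lifts that move any given finite part of the graph parallel to itself across a wall of small weight. We then turn this graph into a measure preserving action.

\subsection{A group acting on a graph}

A \emph{stage} consists of a countable torsion free group $\Gamma$, a surjective homomorphism $\pi:\Gamma\to G_0$ with kernel $N$, and a graph with vertex set $\Gamma$. The graph is invariant under left translation and has median connected components. We call a set of vertices convex if its intersection with every component is convex.

For $Y\subset\Gamma$, put $H_Y=\{n\in N\mid nY=Y\}$. A \emph{piece} is a non-empty convex set $Y$ such that
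\begin{itemize}
\item $\pi(Y)$ is finite and $H_Y$ is finitely generated;
\item $nY\cap Y=\emptyset$ for all $n\in N\setminus H_Y$.
\end{itemize}
A piece is a finite union of cosets $H_Yy$, so there are countably many pieces. Translates of pieces are pieces. A stage is \emph{good} if every finite set lies in a piece. In a good stage, any finite union of pieces $Y$ also lies in a piece: choose one that contains the coset representatives $y$ and their translates by generators of $H_Y$.

The initial stage is the free group $\Gamma_0$ on letters $t_g$, $g\in G_0$, with $\pi(t_g)=g$ and with its Cayley tree. We give all its edges the label $1/4$. This stage is good. Indeed, a finite subtree projects onto a finite connected subgraph of the quotient by $N$, and the component of the preimage of that subgraph containing the subtree is a piece.

We enlarge a stage by an HNN extension
$$\Gamma'=\langle\Gamma,t\mid tht^{-1}=\beta(h)\text{ for }h\in H\rangle\;,\qquad\pi(t)=g\;,$$
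of one of the following two types. In both, the new graph contains all translates of the old edges, with their labels.

\begin{itemize}
\item[(a)] Take a piece $Y$, an element $g\in G_0$ and a number $q$. We require either that $q$ is rational with
$$0<q\leq1/4\qquad\text{and}\qquad\max_{y\in Y}d(\pi(y),g\pi(y))\leq q\;,$$
or that $q=1$ and $g=e$. Put $H=H_Y$ and $\beta=\id$. Add the edges $\{xy,xty\}$, for $x\in\Gamma'$ and $y\in Y$, with label $q$. We call $t$ a \emph{letter with data} $(Y,g,q)$.
\item[(b)] Take a non-trivial $n\in N$. Put $H=\langle n\rangle$, $\beta(n)=n^2$ and $g=e$. Add no further edges.
\end{itemize}
We regard the generators $t_g$ of $\Gamma_0$ as letters with data $(\{1\},g,1/4)$.

\begin{lemm}\label{lem.stage}
Both extensions turn a good stage into a good stage. The old graph is convex in the new one, its components remain distinct, and old pieces remain pieces. Every square is a translate of an old square or, in type (a), of a square $\{y,y',ty',ty\}$ with $y,y'\in Y$ adjacent.
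\end{lemm}

\begin{proof}
The group $\Gamma'$ is torsion free. Let $T$ be its Bass--Serre tree. The vertices of $T$ are the cosets $x\Gamma$, each carrying a copy of the old graph. In type (a), the edge $xH$ of $T$ carries the \emph{strip} $xY\cup xtY$, which is the product of $Y$ with an edge. Each end of a strip meets every component in a convex, and hence connected, set. So the components of the new graph are trees of median graphs as in (M4). This gives all statements except goodness. In type (b) these statements are immediate.

Choose a lift $\hat h\in\Gamma$ of each $h\in G_0$. The kernel $N'$ of $\pi$ on $\Gamma'$ acts on $T$ with one orbit of vertices, and with edge orbits indexed by $G_0$. So $N'$ is the multiple HNN extension of $N$ with stable letters
$$s_h=\hat h\,t\,(\widehat{hg})^{-1}\;,\qquad h\in G_0\;,$$
where $s_h$ conjugates $\widehat{hg}\,H\,(\widehat{hg})^{-1}$ onto $\hat h\,\beta(H)\,\hat h^{-1}$.

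Let $E\subset G_0$ be finite. Choose a piece $Y_1\subset\Gamma$ such that $H_{Y_1}$ contains these two subgroups for every $h\in E$. In type (a), require also that $Y_1$ contains $\hat hY$ and $\widehat{hg}\,Y$ for $h\in E$. Put
$$H'=\langle H_{Y_1},s_h\mid h\in E\rangle\qquad\text{and}\qquad Y'=H'Y_1\;.$$
By Britton's lemma, $H'\cap\Gamma=H_{Y_1}$. So $Y'\cap x\Gamma=xY_1$ for $x\in H'$, and $Y'$ meets no other coset of $\Gamma$. If $n\in N'$ and $nY'$ meets $Y'$, then some element of $H'nH'$ maps a point of $Y_1$ into $Y_1$. That element lies in $H_{Y_1}$, so $n\in H'$. Hence $H_{Y'}=H'$ and $Y'$ has the two properties listed in the definition of a piece.

In type (b), convexity of $Y'$ is clear. In type (a), the cosets $x\Gamma$ with $x\in H'$ span a subtree of $T$. The strips over this subtree are the $H'$-translates of $\hat hY\cup s_h\widehat{hg}\,Y$ with $h\in E$, so they lie in $Y'$. By (M4), a geodesic between two points of $Y'$ crosses only these strips. In between, it runs inside the convex sets $xY_1$. So $Y'$ is convex, and is a piece. As $\Gamma'=N'\Gamma$, any finite subset of $\Gamma'$ lies in $Y'$ once $E$ and $Y_1$ are large enough.
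\end{proof}

Construct a sequence of stages $\Gamma_0\subset\Gamma_1\subset\cdots$ in which every extension of type (a) or (b) that becomes available is later carried out infinitely often. There are countably many, so this is possible. From now on, $\Gamma$, $\pi$, $N$ and the graph $\cG$ denote the unions. The components of $\cG$ are median, and each stage is convex in $\cG$.

We use the following notation.
\begin{itemize}
\item $\Pi$ is the set of components of $\cG$, the component of $1$ is $p$, and $N_p$ is the stabilizer of $p$ in $N$.
\item By Lemma \ref{lem.stage}, all edges in a wall $w$ have the same label $q_w$. We write $W$ for the set of walls with $q_w\leq1/4$.
\item For $x,x'$ in the same component, $\Delta(x,x')$ is the finite set of walls in $W$ that separate them.
\item For a non-empty finite set $F\subset\Gamma$, the group $U_F$ is generated by all $xtx^{-1}$, where $x\in\Gamma$ and $t$ is a letter with data $(Y,g,q)$ such that $F\subset xY$.
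\end{itemize}
Note that $\gamma U_F\gamma^{-1}=U_{\gamma F}$, and that $U_{F'}\subset U_F$ when $F\subset F'$. A letter with data $(\{1\},e,1/4)$ is called \emph{free}. It lies in $N_p$ and generates a free product with the preceding stage.

\begin{lemm}\label{lem.graph}
\begin{enumerate}
\item The group $N$ is perfect and ICC, has trivial centralizer in $\Gamma$, and acts transitively on $\Pi$.
\item For $x\in p$, we have $d(e,\pi(x))\leq\sum_{w\in\Delta(1,x)}q_w$.
\item For every finite $E\subset W$ there is $t\in N_p$ such that the sets $t^rE$, $r\in\Z$, are pairwise disjoint. Moreover, if $w\in E$ lies in $p$ and $\mathfrak h$ is its half-space not containing $1$, the half-spaces $t^r\mathfrak h$ are pairwise disjoint.
\item Every component, every half-space and, under conjugation, every element of $N$ is fixed by some $U_F$.
\item If $1\in F$, then $U_F$ is a convex subset of $p$.
\end{enumerate}
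\end{lemm}

\begin{proof}
1. Type (b) extensions make each $n\in N$ conjugate to $n^2$ inside $N$, so $N$ is perfect. A non-trivial element of $\Gamma$ has infinitely many conjugates under a later free letter. Since $\Gamma_0\subset p$ and $\Gamma=N\Gamma_0$, the action on $\Pi$ is transitive.

2. By left invariance of $d$, the images under $\pi$ of the endpoints of an edge with label $q\leq1/4$ are at distance at most $q$. For the label $1$ they are equal. Follow a geodesic and use (M1).

3. Take a stage $\Gamma_k$ that meets all walls in $E$ and is followed by a free letter $t$. In the next stage, the copies $t^r\Gamma_k$ are joined by the edges $\{t^r,t^{r+1}\}$, and no square involves a new edge. So walls in different copies are distinct. For $r\neq0$, every vertex of $t^r\mathfrak h$ in this stage has nearest point $1$ in $\Gamma_k$, and hence is not in $\mathfrak h$. Both conclusions pass to $\cG$ by (M2).

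4. Let $u=xtx^{-1}$ be a generator of $U_F$, with $F\subset xY$. Every $y\in F$ is adjacent to $uy$, so $u$ fixes the component of $y$. If $F$ contains an edge $(y,y')$, then $(uy,uy')$ is the opposite edge of a square, so $u$ fixes both half-spaces of its wall. If $F$ contains $1$ and $n\in N$, then $n\in xH_Yx^{-1}$, so $n$ commutes with $u$.

5. For each generator $u$, the vertices $1$ and $u$ are adjacent. So $U_F$ is connected. Consider a square with a corner $x$ and adjacent corners $ux$ and $u'x$, where $u,u'\in\Gamma$. By the description of squares in Lemma \ref{lem.stage}, the fourth vertex is $uu'x$ or $u'ux$. So if three vertices of a square lie in a subgroup, the fourth does too. Apply (M3).
\end{proof}

\subsection{The measure preserving action}

Let $V$ be the disjoint union of $W$, $\Pi$, one fixed point, and the coset spaces $\Gamma/U_F$ for all non-empty finite $F$. This is a countable $\Gamma$-set, and every stabilizer contains some $U_F$. By items 1 and 4 of Lemma \ref{lem.graph}, the action is faithful.

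Let $\widehat\Gamma$ be the closure of $\Gamma$ in $\Sym(V)$. By item 4, the actions of $\Gamma$ on half-spaces and on $N$ extend continuously to $\widehat\Gamma$. For $\sigma\in\widehat\Gamma$ we write $\sigma(n)=\sigma n\sigma^{-1}\in N$.

Consider the countably many $\Gamma$-equivariant maps $f$ from a $\Gamma$-orbit in $V$ to $V$. For each of them define $P_f:\F_2^V\to\F_2^V$ by $(P_fa)(v)=a(f(v))$ on the domain of $f$, and by $0$ elsewhere. We claim that
\begin{equation}\label{eq.Gammahat}
\text{every $\sigma\in\Sym(V)$ that commutes with all $P_f$ belongs to $\widehat\Gamma$.}
\end{equation}
Indeed, such a $\sigma$ preserves every orbit and commutes with every $f$. Given $v_1,\ldots,v_r\in V$, choose $U_F$ fixing them, and $\gamma\in\Gamma$ with $\sigma(U_F)=\gamma U_F$. Using the maps $xU_F\mapsto xv_i$, we get $\sigma v_i=\gamma v_i$ for all $i$.

We define three probability spaces with a measure preserving action of $\Gamma$.
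\begin{itemize}
\item $\Omega_0=\F_2^V$, where the coordinates of $a\in\Omega_0$ are independent and equal $1$ with probability $1/4$.
\item $\Omega_1$ consists of pairs $(\omega,c)$. The coordinates of $\omega\in\F_2^W$ are independent, and $\omega_w=1$ with probability $q_w$. The coloring $c:\Gamma\to\F_2$ satisfies $c(x)+c(x')=\omega_w$ for each edge $\{x,x'\}$ in a wall $w\in W$, and $c(x)+c(x')=1$ for each edge with label $1$. A closed path crosses every wall an even number of times. So for given $\omega$ these colorings form a torsor over $\F_2^\Pi$, and we choose $c$ uniformly.
\item $\Omega_2=\F_2^V$ with the Haar measure. Its points are denoted by $b$.
\end{itemize}
On $\Omega_1$, put $y_w=(-1)^{\omega_w}$ and $z_x=(-1)^{c(x)}$. For $S\subset W$ with $\sum_{w\in S}q_w<\infty$, the product $y_S=\prod_{w\in S}y_w$ is almost surely finite. We have
$$z_xz_{x'}=\pm y_{\Delta(x,x')}\quad\text{for $x,x'$ in the same component,}\qquad\tau(y_S)=\prod_{w\in S}(1-2q_w)\;.$$
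Lemma \ref{lem.graph}.3 shows that $N_p$ acts weakly mixingly on the $\omega$-coordinates.

Let $J$ be a countably infinite set and put
$$X=\Omega_0^J\times\Omega_1^J\times\Omega_2^J\;,$$
with the diagonal action of $\Gamma$. Let $\Sigma<\Aut(X,\mu)$ be generated by the following transformations:
\begin{itemize}
\item the finitary permutations of the copies of $\Omega_0$, and those of the copies of $\Omega_1$;
\item the finitary invertible $J\times J$ matrices over $\F_2$, acting on $\Omega_2^J$;
\item for all $i,j\in J$ and all $f$, the \emph{shears}
$$b_j\mapsto b_j+a_i\;,\qquad b_j\mapsto b_j+P_fa_i\;,\qquad b_j\mapsto b_j+\omega_i\;,\qquad c_j\mapsto c_j+a_i|_\Pi\;,$$
where $\omega_i$ is extended by zero to $V$.
\end{itemize}
The group $\Sigma$ commutes with $\Gamma$. As before, $Z$ is its centralizer.

\begin{lemm}\label{lem.Sigma}
The group $\Sigma$ is ICC and satisfies assumption \ref{A1}. There is a continuous homomorphism $Z\to\widehat\Gamma:\vphi\mapsto\sigma_\vphi$ with the following properties. Every $\vphi\in Z$ acts in the same way on all copies of each $\Omega_k$. It acts on $\Omega_0$, on $\Omega_2$ and on $\omega$ by the permutation $\sigma_\vphi$. If $x\in\Gamma$ and $x'$ lies in the image under $\sigma_\vphi$ of the component of $x$, then $\vphi(z_x)z_{x'}$ is a function of $\omega$.
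\end{lemm}

\begin{proof}
The shears commute with each other and generate a normal subgroup with locally finite quotient. So $\Sigma$ is amenable. It is ergodic because it contains all finitary permutations of the three families of copies.

Each element of $\Sigma$ changes, and depends on, only finitely many of the copies that make up $X$. No non-trivial element involves just one copy. Indeed, its permutation parts and its matrix part would be trivial, and shears add linear functions of other copies. Fix one copy and let $\Sigma_0$ be the group of finitary permutations of the three families that fix it. Then $\Sigma_0$ is large, since it moves any other copy to infinitely many places. Its fixed point algebra is the algebra of the chosen copy. So $\Sigma$ is ICC and assumption \ref{A1} holds.

Let $\vphi\in Z$. It preserves these fixed point algebras and commutes with the permutations, so $\vphi=\vphi_0^J\times\vphi_1^J\times\vphi_2^J$. Commutation with $b_j\mapsto b_j+b_i$ says that $\vphi_2$ is additive almost everywhere. So it sends characters to characters, and we may take it to be a continuous automorphism of $\F_2^V$.

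The first shear gives $\vphi_0=\vphi_2$ almost everywhere on $\Omega_0$. So $\vphi_2$ preserves the measure of $\Omega_0$. For that measure, the character attached to a finite set $S\subset V$ has integral $2^{-|S|}$. Hence $\vphi_2$ permutes the coordinates, say by $\sigma$. The second family of shears and \eqref{eq.Gammahat} give $\sigma\in\widehat\Gamma$. The third shear shows that $\vphi_1$ acts on $\omega$ by $\sigma$.

For $\eta\in\F_2^\Pi$, let $T_\eta(\omega,c)=(\omega,c+\eta)$. The last shear gives $\vphi_1T_\eta=T_{\sigma\eta}\vphi_1$ for almost all $\eta$, with respect to a measure of full support. By continuity this holds for all $\eta$. So $\vphi(z_x)z_{x'}$ is invariant under all $T_\eta$ and is a function of $\omega$. Continuity of $\vphi\mapsto\sigma_\vphi$ is seen on $\Omega_2$.
\end{proof}

Denote by $\overline\Gamma$ the closure of $\Gamma$ in $Z$. If $\gamma_i\to\vphi$ with $\gamma_i\in\Gamma$, then $\gamma_in\gamma_i^{-1}$ is eventually equal to $\sigma_\vphi(n)$. Therefore
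\begin{equation}\label{eq.conj}
\vphi n\vphi^{-1}=\sigma_\vphi(n)\qquad\text{for all }\vphi\in\overline\Gamma\;,\ n\in N\;.
\end{equation}
In particular, $\overline\Gamma$ normalizes $N$.

\begin{lemm}\label{lem.normalizer}
Every $\vphi\in Z$ with $\vphi N\vphi^{-1}\subset\Nb$ belongs to $\overline\Gamma$.
\end{lemm}

\begin{proof}
Write $\sigma=\sigma_\vphi$.

{\bf Step 1.} We have $\vphi n\vphi^{-1}=\sigma(n)$ for all $n\in N$.

The element $\kappa(n)=\sigma(n)^{-1}\vphi n\vphi^{-1}$ lies in $\Nb$ and induces the trivial permutation of $V$. By \eqref{eq.conj}, it commutes with $N$. By Lemma \ref{lem.Sigma}, it multiplies $z_1$ by a function of $\omega$. This function is invariant under $N_p$, because $\kappa(n)$ commutes with $N_p$ and fixes $z_1z_m$ for $m\in N_p$. So it is a constant sign. As $N$ is transitive on $\Pi$, the transformation $\kappa(n)$ is either the identity or the flip $c\mapsto c+1$. The flip commutes with $N$, so $\kappa$ is a homomorphism to a group of order two. It is trivial because $N$ is perfect.

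After multiplying $\vphi$ by an element of $\Gamma$, we may assume that $\sigma p=p$. Then $\vphi(z_1)=fz_1$ for a function $f$ of $\omega$ with values $\pm1$. Let $\gamma\in\Gamma$ converge to $\sigma$ in $\widehat\Gamma$. For every half-space $\mathfrak h$, the half-space $\gamma^{-1}\mathfrak h$ is eventually constant. So the vertex $\gamma$ is eventually on a fixed side of each wall of $p$, which we call the \emph{limit side}. In particular, $\Delta(1,\gamma)$ converges pointwise to a set $\Delta\subset W$.

{\bf Step 2.} We have $\sum_{w\in\Delta}q_w<\infty$ and $f=\pm y_\Delta$.

We write $+$ for symmetric differences. Let $m\in N_p$ and $n=\sigma^{-1}(m)$. For $\gamma$ close to $\sigma$,
$$\sigma\Delta(1,n)=\Delta(\gamma,m\gamma)=\Delta(1,\gamma)+\Delta(1,m)+m\Delta(1,\gamma)\;.$$
By Step 1, $\vphi(z_n)=m(f)z_m$. Applying $\vphi$ to $z_1z_n=\pm y_{\Delta(1,n)}$ and passing to the limit, we find that $\Delta+m\Delta$ is finite and
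\begin{equation}\label{eq.cocycle}
f\,m(f)=\pm y_{\Delta+m\Delta}\qquad\text{for all }m\in N_p\;.
\end{equation}

Choose a finite set $E\subset W$ such that $f$ is within $1/4$, in $\|\cdot\|_2$, of its conditional expectation onto the coordinates in $E$. Then $f\,m(f)$ is within $1/2$ of a function of the coordinates in $E\cup mE$. So its conditional expectation onto those coordinates has $2$-norm at least $1/2$. By \eqref{eq.cocycle}, this means that
$$\prod_{w\in(\Delta+m\Delta)\setminus(E\cup mE)}(1-2q_w)\geq1/2\;.$$

Let $E_1\subset\Delta\setminus E$ be finite, and apply Lemma \ref{lem.graph}.3 to $E\cup E_1$. For $w\in E_1$, at most one of the disjoint half-spaces $t^r\mathfrak h$ is a limit side. So $t^rw\in\Delta$ for at most one $r\neq0$. Thus for large $r$, the element $m=t^{-r}$ satisfies $E_1\cap(m\Delta\cup mE)=\emptyset$. We conclude that $\prod_{w\in E_1}(1-2q_w)\geq1/2$. As $E_1$ was arbitrary, $\sum_{w\in\Delta}q_w<\infty$.

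Now \eqref{eq.cocycle} says that $fy_\Delta$ is an eigenfunction for $N_p$. By weak mixing it is a constant sign.

{\bf Step 3.} For every finite $F\ni1$ and $\eps>0$, there is $\gamma\in\Gamma$ with $\gamma U_F=\sigma(U_F)$ and $\|z_\gamma-\vphi(z_1)\|_2<\eps$.

The coset $\sigma(U_F)$ is a convex subset of $p$ by Lemma \ref{lem.graph}.5. It contains every element of $\Gamma$ close enough to $\sigma$. Fix $x_0$ in it. The set $\Delta_0=\Delta+\Delta(1,x_0)$ consists of the walls in $W$ that lie in $p$ and whose limit side does not contain $x_0$. Its labels are summable.

Let $E\subset\Delta_0$ be finite. Choose $x_1\in\sigma(U_F)$ on the limit side of all walls in $E$. Then choose $x_2\in\sigma(U_F)$ on the limit side of all walls in $\Delta(x_0,x_1)$. The median $\gamma$ of $x_0,x_1,x_2$ lies in $\sigma(U_F)$. By (M1),
$$E\subset\Delta(x_0,\gamma)=\Delta(x_0,x_1)\cap\Delta(x_0,x_2)\subset\Delta_0\;.$$
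So $\Delta+\Delta(1,\gamma)\subset\Delta_0\setminus E$. For $E$ large enough, $z_\gamma=\pm y_{\Delta(1,\gamma)}z_1$ is within $\eps$ of $\pm y_\Delta z_1=\pm\vphi(z_1)$.

If the sign is wrong, take a letter $s$ with data $(Y,e,1)$, where $F\subset Y$. Then $s\in U_F$ and $z_{\gamma s}=-z_\gamma$, so we replace $\gamma$ by $\gamma s$.

{\bf End of the proof.} Step 3 gives a sequence $\gamma_i\in\Gamma$ with $\gamma_i\to\sigma$ in $\widehat\Gamma$ and $\gamma_i(z_1)\to\vphi(z_1)$. For $n\in N$ and large $i$, we have $\gamma_in=\sigma(n)\gamma_i$. By Step 1,
$$\gamma_i(z_n)=\sigma(n)\gamma_i(z_1)\to\sigma(n)\vphi(z_1)=\vphi(z_n)\;.$$
The $z_n$ and the $y_w$ generate $\rL^\infty(\Omega_1)$, because $N$ is transitive on $\Pi$. So $\gamma_i\to\vphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.groups}]
Lemma \ref{lem.normalizer} and \eqref{eq.conj} show that $K=\overline\Gamma$ and that assumption \ref{A3} holds. Assumption \ref{A1} is part of Lemma \ref{lem.Sigma}. The group $N$ is perfect and ICC by Lemma \ref{lem.graph}. It is not ergodic, because $V$ has a fixed point.

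A letter $t$ with data $(Y,g,q)$ and $q\leq1/4$ lies in $U_F$ for every finite $F\subset Y$. It satisfies $\|t(z_x)-z_x\|_2^2=4q$ for all $x\in Y$. Since every finite set lies in a piece, we obtain:
\begin{itemize}
\item[$(*)$] For every neighborhood $O$ of $1$ in $K$, there are a piece $Y$ and a rational $q\in(0,1/4]$ such that every letter with data $(Y,g,q)$, for any $g$, belongs to $O$.
\end{itemize}

Take $O$, $Y$ and $q$ as in $(*)$, and let $t_1,t_2,\ldots$ be the successive letters with data $(Y,e,q)$. They lie in $N\cap O$, so $N$ is not discrete and assumption \ref{A2} holds. Let $s$ be a free letter added after a stage containing $H_Y$. Its centralizer $U$ in $K$ is open and meets $H_Y$ trivially. If $n\in N\cap U$ is non-trivial and $j$ is large, Britton's lemma shows that $t_jnt_j^{-1}$ does not belong to the stage preceding $t_j$. This proves assumption \ref{A4}.

It remains to identify $K/\Nb$. Suppose that $\gamma_i\in\Gamma$ and $\gamma_i\to1$ in $K$. Then $\gamma_i\in p$ eventually, and
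$$\prod_{w\in\Delta(1,\gamma_i)}(1-2q_w)=|\tau(z_1z_{\gamma_i})|\to1\;.$$
By Lemma \ref{lem.graph}.2, $\pi(\gamma_i)\to e$. So $\pi$ extends to a continuous homomorphism $K\to G$, which factors through $K/\Nb$.

Conversely, take $O$, $Y$ and $q$ as in $(*)$. Since $\pi(Y)$ is finite, every $g\in G_0$ close enough to $e$ satisfies $\max_{y\in Y}d(\pi(y),g\pi(y))\leq q$. A letter with data $(Y,g,q)$ then exists, and it is a lift of $g$ lying in $O$. So the homomorphism $G_0=\Gamma/N\to K/\Nb$ is continuous, and it extends continuously to $G$. The two homomorphisms are inverse to each other on dense subgroups, hence everywhere. Therefore $K/\Nb\cong G$.
\end{proof}

\end{document}
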